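\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C\mkern1mu P}}
\newcommand{\RP}{\mathbb{R\mkern1mu P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Positive curvature and cyclic symmetry]{Positively curved metrics on $\Sph^2\times\Sph^2$\\ with large cyclic symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Much of what is known about the topology of positively curved
manifolds is known in the presence of symmetry. The model result is
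the theorem of Hsiang and Kleiner \cite{HK}: a closed orientable
$4$-manifold with positive sectional curvature and a non-trivial
isometric circle action is homeomorphic to $\Sph^4$ or $\CP^2$. Grove
and Wilking \cite{GW} later strengthened the conclusion to a
diffeomorphism.

One would like to replace the torus in theorems of this kind by a
finite subgroup of large order. For the maximal symmetry rank theorem
this was done by Fang and Rong \cite{FR}. In dimension four the problem
was taken up by Yang \cite{Ya}, who bounded the Euler characteristic in
the presence of an isometry of large prime order, and then by Hicks
\cite{Hi} and Fang \cite{Fa}. Fang proved that there is a constant $C_0$
with the following property. If a group of odd order at least $C_0$
acts effectively by isometries on a closed oriented positively curved
$4$-manifold, then the manifold is homeomorphic to $\Sph^4$ or $\CP^2$,
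or else the group is cyclic.

\smallskip

This leaves the case which is closest to a circle action. Does an
isometry of sufficiently large order force a closed orientable
positively curved $4$-manifold to be $\Sph^4$ or $\CP^2$? Brendle and
Hung \cite{BH} recently constructed a positively curved metric on
$\Sph^2\times\Sph^2$, so that there is now a manifold on which to test
the question. To our knowledge it has remained open. We show that the
answer is no.

\begin{main}
Let $q$ be a positive integer and $A$ a rotation of $\Sph^2$ by the
angle $2\pi/q$. Then $\Sph^2\times\Sph^2$ has a metric of positive
sectional curvature for which $(x,y)\mapsto (Ax,Ay)$ and
$(x,y)\mapsto(x,-y)$ are isometries.
\end{main}

Thus every finite subgroup of the diagonal circle preserves a
positively curved metric, although the circle itself preserves none.
The metrics descend to $\Sph^2\times\RP^2$. Together with Fang's
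theorem we obtain:

\begin{cor*}
A group of odd order at least $C_0$ acts effectively by isometries of
some positively curved metric on $\Sph^2\times\Sph^2$ if and only if it
is cyclic.
\end{cor*}

The metrics live on a sphere bundle with small fibers. Let $(\Sigma,g)$
be a closed oriented surface with Gauss curvature $K>0$, and let $E$ be
an oriented Euclidean bundle of rank three over $\Sigma$ with a metric
connection. We regard its curvature as a section $F$ of $E$. Let
$\pi\colon M\to\Sigma$ be the unit sphere bundle and $g_V$ the round
metric on the fibers, extended by zero on the horizontal space. For a
symmetric $2$-tensor $h$ on $M$ we set
$$g_\e=\pi^*g+\e^2g_V+\e^4h .$$
A {\it flag} $(X,p,V)$ consists of a unit vector $X\in T_x\Sigma$ and
orthonormal vectors $p,V\in E_x$. We write $n=p\times V$, and denote by
$\cL h(X,p,V)$ the linearized curvature defined in \eqref{L} below.

\begin{main}
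The metrics $g_\e$ have positive sectional curvature for all small
$\e>0$ provided that, for all flags,
$$\langle F,n\rangle^2+4\,\cL h(X,p,V)>\frac1K\,\langle\nabla_XF,n\rangle^2 .$$
\end{main}

For $h=0$ this is the inequality of Strake and Walschap \cite{SW} and of
Chaves, Derdzinski and Rigas \cite{CDR}. For the tensors $h_Q$ of
Section 1 it is Tapp's soul inequality \cite{Ta}. We will need arbitrary
tensors $h$.

\smallskip

To prove Theorem B we put a plane into a normal
form adapted to the fibration. As in the work of Verdiani and Ziller
\cite{VZ} on the Hopf fibrations, the planes at which
positivity first fails need not be vertical,
horizontal or vertizontal. We then
find the minimal curvature near a model in which the inequality
of Theorem B holds weakly. The model is a small fiber analogue of the
metric of Cheeger and M\"uter \cite{Ch,Mu}. Perturbing that metric and
averaging over its flat tori is the strategy of \cite{BH}; the averaging
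goes back to \cite{BDS}. Perturbations which oscillate along a circle
were used by Ottenburger \cite{Ot} on circle bundles over
$\Sph^2\times\Sph^2$.

The new feature is that the model exists over every nearly round base.
This reduces Theorem A to a question about the invariant measures of a
geodesic flow on $\Sph^2$. On a slightly prolate sphere, a rotationally
invariant perturbation takes care of all geodesics except the meridians.
The meridians are then treated by two perturbations of frequency $q$,
one of the connection and one of the base. The proof does not depend on
\cite{BH}.

\section{Preliminaries}

We write $U\Sigma$ for the unit tangent bundle, $\cX$ for the generator
of the geodesic flow $\phi_t$, and $J$ for the rotation by $\pi/2$. The
section $F$ is defined by $R^\nabla(X,JX)\xi=F\times\xi$ for
$X\in U\Sigma$.

Given a flag, let $\gamma$ be the geodesic with $\gamma'(0)=X$, and
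extend $p,V,n$ to parallel fields along $\gamma$. A prime will denote
the derivative along $\gamma$. Thus, if $f=\langle F,n\rangle$, then
$f'=\langle\nabla_XF,n\rangle$. The flag determines a strip
$$(t,\vt)\longmapsto \cos\vt\ p(t)+\sin\vt\ V(t)\in M ,$$
on which $\partial_t$ is horizontal and $\partial_\vt$ is vertical. We
pull $h$ back to the strip and define $\cL h(X,p,V)$ to be the value at
$(0,0)$ of
\begin{equation}\label{L}
\partial_t\partial_\vt h_{t\vt}
-\tfrac12\big(\partial_t^2h_{\vt\vt}+\partial_\vt^2h_{tt}\big).
\end{equation}
This is the linearization of the Gauss curvature at a flat metric. It is
unchanged by affine coordinate changes of determinant $\pm1$. In
particular it does not depend on the signs of $X$ and $V$.

If $Q$ is a field of quadratic forms on $E$, let $h_Q$ be the tensor
which vanishes when one argument is horizontal, and which satisfies
$h_Q(V,V)=-\frac12Q(p\times V)$ for vertical vectors $V$ at $p$. On a
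strip its only component is $h_{\vt\vt}=-\frac12Q(n)$, and hence
\begin{equation}\label{hQ}
4\,\cL h_Q=Q(n)''.
\end{equation}

\bigskip

We next recall the geometry of the connection metric
$g^0_\e=\pi^*g+\e^2g_V$, see \cite[Ch.~9]{Be}. Its fibers are totally
geodesic, and the O'Neill tensor is $A_X(JX)=\pm\frac12F\times p$. We use
the convention that $R(a,b,b,a)$ is the unnormalized sectional
curvature. Let $X,Y$ be horizontal and $U,W$ vertical at $p$, orthonormal
with respect to $g^0_\e$, and let $f,f'$ belong to the flag $(X,p,\e U)$.
O'Neill's formulas give
\begin{equation}\label{oneill}
\begin{aligned}
&R(X,Y,Y,X)=K+O(\e^2), && R(U,W,W,U)=\e^{-2},\\
&R(X,U,U,X)=\tfrac14\e^2f^2, && R(X,Y,X,U)=\pm\tfrac12\e f'.
\end{aligned}
\end{equation}
The components with exactly three vertical entries vanish, and those
with exactly two are bounded as $\e\to0$.

The Levi-Civita connection of $g^0_\e$ has the form
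$\nabla^\e=\nabla^0+\e^2S$, with a connection $\nabla^0$ and a tensor $S$
which are independent of $\e$. Here $S$ vanishes on pairs of horizontal
and on pairs of vertical vectors, and $S(X,V)=S(V,X)=A_XV$, computed in
$g_1^0$. On a strip, both families of coordinate lines are geodesics, and
$\nabla^\e_{\partial_\vt}\partial_t=\e^2A_{\partial_t}\partial_\vt$. Hence
the coordinate fields of a strip are parallel with respect to $\nabla^0$.

\section{Positive curvature on sphere bundles}

In this section we prove Theorem B. We first compare the curvature
tensor $\tilde R$ of $g_\e$ with the curvature tensor $R$ of $g^0_\e$.
Let
$$\Gamma(a,b,c)=\tfrac12\big(\nabla^\e_ah(b,c)+\nabla^\e_bh(a,c)-\nabla^\e_ch(a,b)\big).$$
The formula for the curvature of a sum of two metric tensors reads
\begin{align*}
\tilde R(a,b,c,d)=R(a,b,c,d)+\e^4\big(&h(R(a,b)c,d)
+\nabla^\e_a\Gamma(b,c,d)\\
&-\nabla^\e_b\Gamma(a,c,d)\big)+\e^8\,g_\e^{-1}*\Gamma*\Gamma ,
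\end{align*}
where $*$ denotes a contraction. Measure all tensors with the fixed
metric $g^0_1$. Then $g_\e^{-1}=O(\e^{-2})$, so the last term is
$O(\e^6)$. Up to $O(\e^2)$, the bracket may be computed with $\nabla^0$.
If $(a,b,c,d)=(\partial_t,\partial_\vt,\partial_\vt,\partial_t)$, its
value is then $\cL h$, since these fields are $\nabla^0$-parallel.

Passing to the frame $X,Y,U,W$, we see that a component with $j$ vertical
entries changes by $O(\e^{4-j})$, and that
\begin{equation}\label{mixed}
\tilde R(X,U,U,X)=\e^2\big(\tfrac14f^2+\cL h\big)+O(\e^4).
\end{equation}

\smallskip

Now consider an arbitrary two-plane. Choose a $g^0_\e$-orthonormal basis
of it which diagonalizes the squared length of the horizontal
projection. The horizontal parts of the basis vectors are then
orthogonal, and so are the vertical parts. For a suitable frame
$X,Y,U,W$ the basis is thus $a_1X+a_2W$, $b_1Y+b_2U$. Its exterior
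product is
$$x_1\,X\wedge U+x_2\,W\wedge Y+y\,X\wedge Y+v\,W\wedge U,$$
where
\begin{equation}\label{pluecker}
x_1^2+x_2^2+y^2+v^2=1,\qquad x_1x_2=yv .
\end{equation}
Let $\kappa_1,c_1$ be the values of $\frac14f^2+\cL h$ and $\pm\frac12f'$
at the flag $(X,p,\e U)$, and $\kappa_2,c_2$ their values at
$(Y,p,\e W)$. By assumption and compactness, $\kappa_i-c_i^2/K$ has a
positive lower bound. By \eqref{oneill} and \eqref{mixed}, and with
suitable signs of the $c_i$, the curvature of the plane is a positive
multiple of
\begin{equation}\label{curv}
\begin{aligned}
&\e^2(\kappa_1x_1^2+\kappa_2x_2^2)+2\e y(c_1x_1+c_2x_2)+Ky^2+\e^{-2}v^2+L\,yv\\
&\qquad+O\big(\e^4+\e^3|y|+\e^2y^2+\e|v|+v^2\big).
\end{aligned}
\end{equation}
Here $L$ is bounded. It collects the coefficients of $yv$ and of
$x_1x_2$, which we have combined by means of \eqref{pluecker}.

Assume that \eqref{curv} is non-positive for a sequence of planes with
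$\e\to0$. Comparing the remaining terms with $Ky^2+\e^{-2}v^2$, we find
$y=O(\e)$ and $v=O(\e^2)$. The term $Lyv$ and the error term are
therefore $O(\e^3)$. Moreover, \eqref{pluecker} shows that
$x_1x_2\to0$ and $x_1^2+x_2^2\to1$. After passing to a subsequence, and
by symmetry, we may assume that $x_2\to0$. Divided by $\e^2$, the
expression \eqref{curv} is then at least
$$\kappa_1x_1^2+2c_1x_1\frac y\e+K\frac{y^2}{\e^2}+o(1)\ \ge\
\Big(\kappa_1-\frac{c_1^2}K\Big)x_1^2+o(1).$$
This is eventually positive, a contradiction. Theorem B follows.

\section{Minimal curvature near the model connections}

From now on $\Sigma=\Sph^2$, and we assume that
\begin{equation}\label{assume}
|K-1|<\tfrac1{20},\qquad |dK|<\tfrac1{10},\qquad 0<\lambda\le\tfrac15,
\qquad c=\frac1{4\lambda^2}.
\end{equation}
Let $E=T\Sigma\oplus\R e$, and regard $M$ as the bundle of rays in $E$.
The map $Y+ae\mapsto Y+ax\in\R^3$, for $Y\in T_x\Sph^2$, identifies $M$
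with $\Sph^2\times\Sph^2$. Under this identification the rotations of
$\Sigma$ act diagonally, and $p\mapsto-p$ becomes $(x,y)\mapsto(x,-y)$.

A second metric $\bar g$ on $\Sigma$ defines the inner product
$\bar g\oplus1$ on $E$, and the metric connection
$$\nabla_Xe=X,\qquad \nabla_XY=\bar\nabla_XY-\bar g(X,Y)\,e .$$
This is the classical Cartan connection which rolls $(\Sigma,\bar g)$ on
the unit sphere. Its curvature annihilates $e$, and is given on $T\Sigma$
by
$$R^\nabla(X,Y)Z=(\bar K-1)\big(\bar g(Y,Z)X-\bar g(X,Z)Y\big).$$
Hence $F=\pm\bar m\,e$, where $\bar m$ is $\bar K-1$ times the ratio of
the area forms of $\bar g$ and $g$.

We fix a symmetric $2$-tensor $k$ and a $1$-form $\sigma$ on $\Sigma$,
and extend $\sigma$ to $E$ by $\sigma(e)=0$. For small $s\ge0$ we set
$$\bar g=\lambda^2(g+sk),\qquad
Q(n)=c\,\langle n,e\rangle^2+2s\,\langle n,e\rangle\,\sigma(n),\qquad
h=h_Q+s^2\hat h .$$
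The tensor $\hat h$ on $M$ is independent of $s$ and will be chosen
later. By Theorem B and \eqref{hQ}, we want
$$\cM=f^2-\frac{f'^2}K+Q(n)''+4s^2\cL\hat h$$
to be positive on all flags.

\smallskip

For $X\in U\Sigma$ let $N=JX$, and define functions on $U\Sigma$ by
\begin{equation}\label{rb}
m=K-\lambda^2,\quad
r=\lambda\big((\nabla^g_Xk)(X,N)-\tfrac12(\nabla^g_Nk)(X,X)\big),\quad
b=\frac{\sigma(N)}\lambda .
\end{equation}
Let $\nu=N/\lambda+O(s)$ be the $\bar g$-unit normal of $X$. Then
$\bar m=m+O(s)$ in $C^1$, and along a geodesic of $g$ we have
$\bar\nabla_XX=O(s)$ and $\bar g(\bar\nabla_XX,\nu)=sr+O(s^2)$.

For a flag, set $y=\langle n,e\rangle$ and $w=\langle n,\nu\rangle$. Since
$n$ is parallel, $y'=\langle n,X\rangle$. With $d=|y|+|y'|+s$ we thus have
$n=w\nu+O(d)$, and
$$y''=\langle n,\bar\nabla_XX\rangle-\bar g(X,X)\,y=-\lambda^2y+srw+O(sd).$$
For $s=0$ the field $\nu$ is parallel along the geodesic. It follows that
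$\sigma(n)$, $\sigma(n)'$ and $\sigma(n)''$ are equal to $wb$, $wb'$ and
$wb''$, up to $O(d)$. Finally $f=\pm\bar my$. Substituting all this, we
obtain
\begin{equation}\label{expansion}
\begin{aligned}
\cM=P(y,y')&+2sw\big((cr+b''-\lambda^2b)\,y+2b'y'\big)\\
&+2s^2w^2br+4s^2\cL\hat h+O(sd^2),
\end{aligned}
\end{equation}
where
$$P(\alpha,\beta)=m^2\alpha^2-\frac{(m'\alpha+m\beta)^2}K+2c\,(\beta^2-\lambda^2\alpha^2).$$
By \eqref{assume} we have $m>0.9$ and $c>6$, and hence
\begin{equation}\label{P}
P(\alpha,\beta)\ge\Big(m^2-\frac12-\frac{2m'^2}K\Big)\alpha^2
+\Big(2c-\frac{2m^2}K\Big)\beta^2\ge\frac{\alpha^2}4+c\beta^2 .
\end{equation}
So for $s=0$ we have $\cM\ge0$, with equality exactly when $n=\pm\nu$.
These will be called the {\it null flags}. Notice that this holds for
every base metric which satisfies \eqref{assume}.

For $s>0$ the minimum of $\cM$ moves away from the null flags by an
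amount of order $s$. To locate it we define
\begin{equation}\label{G}
\begin{gathered}
\Psi(\alpha,\beta)=P(\alpha,\beta)+2(cr+b''-\lambda^2b)\,\alpha+4b'\beta+2br,\\
G=\min_{\alpha,\beta}\Psi(\alpha,\beta).
\end{gathered}
\end{equation}
By \eqref{P}, $G$ is a smooth function on $U\Sigma$. At each point it is a
quadratic form in $(r,b,b',b'')$, whose coefficients depend smoothly on
$K$, $m$ and $m'$. If $X$ is replaced by $-X$, then $r,b,b'',m'$ change
sign and $b'$ does not. Replacing $\alpha$ by $-\alpha$ as well, we see
that $G(-X)=G(X)$.

\bigskip

We can now state the result of this section.

\smallskip

\noindent{\bf Claim.} {\it Assume that $\int G\,d\mu>0$ for every
probability measure $\mu$ on $U\Sigma$ which is invariant under the
geodesic flow. Then $M$ has a metric of positive sectional curvature. It
is invariant under $p\mapsto-p$, and under every orientation preserving
isometry of $g$ which preserves $k$ and $\sigma$.}

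\smallskip

We first show that it suffices to find $\hat h$ such that, for the
connection with $s=0$,
\begin{equation}\label{null}
G(X)+4\,\cL\hat h(X,p,V)>0\qquad\text{on all null flags.}
\end{equation}
Indeed, suppose that $\cM\le0$ at a sequence of flags with $s\to0$. Then
\eqref{expansion} and \eqref{P} imply $y,y'=O(s)$, and hence $w^2\to1$.
Along a subsequence the flags converge to a null flag, and
$(wy/s,\,wy'/s)$ converges to some $(\alpha,\beta)$. Dividing
\eqref{expansion} by $s^2$ gives $\Psi(\alpha,\beta)+4\cL\hat h\le0$ in the
limit, which contradicts \eqref{null}. Thus $\cM>0$ for small $s>0$. We
fix such an $s$ and apply Theorem B.

\smallskip

To construct $\hat h$, observe that the time average
$G_T=\frac1{2T}\int_{-T}^TG\circ\phi_t\,dt$ is positive everywhere for
some $T$. Otherwise the uniform measures on a sequence of longer and
longer orbit segments would subconverge to an invariant measure with
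$\int G\,d\mu\le0$. Two integrations by parts show that the smooth
function
$$\xi=\frac1{4T}\int_{-T}^T(T-|t|)^2\,G\circ\phi_t\,dt$$
satisfies $G+\cX^2\xi=G_T$. Choose $a,B>0$ with $G_T\ge2a$ and
$|\cX^2\xi|\le B$.

For $s=0$ we define
$$\Phi\colon U\Sigma\times\R/2\pi\Z\to M,\qquad
\Phi(X,\vt)=\cos\vt\ e+\sin\vt\ X/\lambda .$$
This map satisfies $\Phi(-X,-\vt)=\Phi(X,\vt)$, and it takes
$U\Sigma\times(0,\pi)$ diffeomorphically onto the complement of the two
sections $\pm e$. On that complement we regard $\vt$ and $\xi$ as
functions.

Up to the signs of $X$ and $V$, every null flag has the form
$(X,\Phi(X,\vt_0),\partial_\vt\Phi(X,\vt_0))$ with $0\le\vt_0\le\pi$. Since
$e'=X$ and $X'=-\lambda^2e$, its strip is
$(t,\vt)\mapsto\Phi(\gamma'(t),\vt_0+\vt-\lambda t)$. The shear has
determinant one, so we may evaluate \eqref{L} in the parametrization
$(t,\vt)\mapsto\Phi(\gamma'(t),\vt)$ instead.

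Let $\chi$ be a smooth, even, $2\pi$-periodic function with
$0\le\chi\le1$ which vanishes near $0$ and $\pi$. We choose it such that
the mean value $\chi_0$ of $1-\chi$ is at most $a/B$. Let $\psi$ be an even
$2\pi$-periodic solution of $\partial_\vt^2\psi=B(1-\chi-\chi_0)$, and set
$$\hat h=-\tfrac12\big(\chi(\vt)\,\xi\,d\vt^2+\psi(\vt)\,\pi^*g\big).$$
Near the two sections, $\chi$ vanishes and $\psi$ is an affine function of
$\vt^2$, respectively of $(\pi-\vt)^2$. Hence $\hat h$ is smooth on $M$. On
the null flags we have
$$G+4\,\cL\hat h=G+\chi\,\cX^2\xi+\partial_\vt^2\psi
\ \ge\ 2a-B(1-\chi)+B(1-\chi-\chi_0)\ \ge\ a,$$
which is \eqref{null}.

Every step of the construction is invariant under the orientation
preserving isometries of $g$ which preserve $k$ and $\sigma$. The map
$p\mapsto-p$ preserves $g^0_\e$ and $h_Q$, and takes the null flags over
$X$ to null flags over $X$. Averaging $\hat h$ under this map therefore
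preserves \eqref{null}. This proves the Claim.

\section{Positive curvature on $\Sph^2\times\Sph^2$}

We now prove Theorem A by choosing $g$, $\lambda$, $k$ and $\sigma$ to which
the Claim applies. Since $\Z_q\subset\Z_{2q}$, we may assume that $q$ is
even.

\smallskip

We start with a slightly prolate sphere of revolution. For small
$\kappa>0$ and $-1\le x\le1$ let
$$g_0=\frac{dx^2}{\rho^2}+\rho^2d\theta^2=du^2+\rho(u)^2d\theta^2,\qquad
\rho^2=(1-x^2)-\kappa(1-x^2)^2,$$
where $u\in[0,\ell]$ is arc length, $dx=\rho\,du$, and the orientation is
such that $J\partial_u=\partial_\theta/\rho$. This is a smooth metric on
$\Sph^2$ with $K=1+\kappa(6x^2-2)$. For functions of $u$, a prime denotes
$d/du$. Consider the quadratic form
$$I(f)=\int_0^\ell\Big(f^2-\frac{f'^2}K\Big)du .$$
We have $\rho'=-x\big(1-2\kappa(1-x^2)\big)$. With $x=\cos\tau$ and
$S=\sin^2\tau$, this gives
\begin{align*}
I(\rho)&=\int_0^\pi\Big(S-x^2+\kappa\big(-\tfrac12S^2+\tfrac72x^2S-2x^2+6x^4\big)\Big)d\tau+O(\kappa^2)\\
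&=\tfrac{3\pi}2\,\kappa+O(\kappa^2).
\end{align*}
We fix $\kappa$ so small that $I(\rho)>0$ and that $K$ satisfies
\eqref{assume}. Since $\rho$ vanishes at $0$ and $\ell$, it is an $H^1$
limit of functions with compact support in $(0,\ell)$. So we can fix such
a smooth function $f_0$, and then $\lambda\le\frac15$, with
\begin{equation}\label{gain}
I(f_0)>4\lambda^2\int_0^\ell f_0'^2\,du .
\end{equation}

Let $z(X)=g_0(X,\partial_\theta)$ be the Clairaut integral. Zero is a
regular value of $z$, and $\Lambda=\{z=0\}\subset U\Sigma$ is the torus of
unit vectors tangent to the closed meridians. Thus a smooth function
which vanishes on $\Lambda$ is $O(|z|)$.

The rotations act freely on $\Lambda$. Using an equivariant tubular
neighborhood we obtain coordinates $(\tau,\tilde\theta,z)$ near $\Lambda$,
with $\tau\in\R/2\ell\Z$ and $\tilde\theta\in\R/2\pi\Z$. In these
coordinates the rotations translate $\tilde\theta$, and
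\begin{equation}\label{flow}
\cX=(1+O(z))\,\partial_\tau+\big(z\,\omega(\tau)+O(z^2)\big)\,\partial_{\tilde\theta}.
\end{equation}
On $\Lambda$, away from the poles, we may assume that $\tilde\theta$ is
equal to $\theta$ or $\theta+\pi$.

We claim that the mean value $\bar\omega$ of $\omega$ is not zero. If it
were, the differential of $\phi_{2\ell}$ along $\Lambda$ would be the
identity modulo $\cX$. All normal Jacobi fields along a closed meridian
would then have period $2\ell$. The solution of $j''+Kj=0$ with $j(0)=1$
and $j'(0)=0$ is even, so it would satisfy $j'(\ell)=0$. By Sturm
separation with $\rho$, it has exactly one zero in $(0,\ell)$. Thus $j'$
first decreases and then increases, and $f_1=-j'$ is positive on
$(0,\ell)$. But $(f_1'/K)'+f_1=0$, and hence
$$I(f_0)=-\int_0^\ell\frac{f_1^2}K\,\big((f_0/f_1)'\big)^2du\le0 .$$
This contradicts \eqref{gain}.

\bigskip

We next choose two pairs $(k_i,\sigma_i)$, and compute their functions
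\eqref{rb} and \eqref{G} with respect to $g_0$. The first pair is
rotationally invariant:
$$k_1=2x\,g_0,\qquad\sigma_1=-c\,dx .$$
Since $N(x)=-z$, and $z$ is constant along geodesics, we obtain
\begin{equation}\label{first}
(r,b,b',b'')=(\lambda z,\ cz/\lambda,\ 0,\ 0).
\end{equation}
The linear terms in $\Psi$ cancel, and the function $G$ of this pair is
$$G_{11}=2br=2cz^2 .$$

The second pair is adapted to the meridians. Define functions with
compact support in $(0,\ell)$ by
$$y_0=\frac{f_0}m,\qquad b_0=-cy_0,\qquad
r_0=y_0''+\lambda^2y_0-\frac1c\Big(mf_0-\frac{m'f_0'}K\Big),$$
and let
$$k_2=-\frac{2\rho\,r_0}{\lambda q}\,\sin(q\theta)\,du^2,\qquad
\sigma_2=\lambda\rho\,b_0\cos(q\theta)\,d\theta .$$
At $X=\partial_u$ this pair has $r=r_0\cos q\theta$ and $b=b_0\cos q\theta$.
Its function $G$ therefore satisfies
$$G_{22}(\pm\partial_u)=G_0(u)\cos^2q\theta ,$$
where $G_0$ is the minimum of the polynomial $\Psi$ formed with $r_0$ and
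$b_0$. The functions $r_0,b_0$ were chosen so that this polynomial
satisfies
$$\Psi(y_0+\alpha,\,y_0'+\beta)=f_0^2-\frac{f_0'^2}K-2c\,(y_0y_0')'
-\frac{2mf_0'}K\,\beta+P(\alpha,\beta),$$
as one checks by expanding the left hand side. By \eqref{P}, and since
$m<K$, the sum of the last two terms is at least
$-f_0'^2/c=-4\lambda^2f_0'^2$. Hence \eqref{gain} implies
\begin{equation}\label{second}
\bar G_0:=\frac1\ell\int_0^\ell G_0\,du>0 .
\end{equation}

This leaves the meridians on which $\cos q\theta=0$. We change the base so
that they are no longer geodesics. Let $\zeta(u)\ge0$ have compact support
in $(0,\ell)$ and mean value $1$. For small $\eta>0$ our final choice is
\begin{gather*}
g=\Big(1-\frac{2\eta^2}q\,\zeta(u)\cos q\theta\Big)du^2+\rho^2d\theta^2,\\
k=k_1+\eta k_2,\qquad \sigma=\sigma_1+\eta\sigma_2 .
\end{gather*}
These data are invariant under the rotation by $2\pi/q$, and $g$ satisfies
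\eqref{assume} when $\eta$ is small.

We identify the unit tangent bundles of $g$ and $g_0$ by rescaling the
$\partial_u$ component. This preserves $z$. The geodesic flow of $g$ is
then generated by a vector field $\cX_\eta=\cX+O(\eta^2)$, and the
Euler--Lagrange equation for $\theta$ says that
\begin{equation}\label{force}
\cX_\eta z=\eta^2\,\zeta\sin(q\theta)\,\dot u^2 .
\end{equation}
Here and below, the constants in error terms may depend on the choices
made so far, but not on $\eta$.

Passing from $g_0$ to $g$ changes $(r,b,b',b'')$ for each of the two pairs,
as well as the coefficients of the quadratic form $G$, by $O(\eta^2)$. In
view of \eqref{first}, the function $G$ of $(g,k,\sigma)$ is therefore
\begin{equation}\label{total}
G=2cz^2+2\eta\,G_{12}+\eta^2G_{22}+O(\eta^2|z|+\eta^3).
\end{equation}
The term $G_{12}$ is the polarization, computed in $g_0$, between the two
pairs. By \eqref{first} it has the form $G_{12}=zH$ with $H$ smooth. The
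first pair is rotationally invariant and the second has mean zero under
the rotations. Hence $H$ has mean zero under the rotations.

\bigskip

Let $\mu$ be a probability measure which is invariant under $\cX_\eta$, and
set $Z^2=\int z^2d\mu$. For every fixed smooth function $\xi$ we have
\begin{equation}\label{cob}
\int\cX\xi\,d\mu=\int(\cX-\cX_\eta)\xi\,d\mu=O(\eta^2).
\end{equation}
If two fixed smooth functions have the same mean value on each closed
meridian, their difference has the form $\cX\xi+O(|z|)$. By \eqref{cob}
their integrals then differ by $O(Z+\eta^2)$.

Let $C_q$ and $S_q$ be smooth functions on $U\Sigma$ which agree with
$\cos q\tilde\theta$ and $\sin q\tilde\theta$ near $\Lambda$. As $q$ is even,
they agree with $\cos q\theta$ and $\sin q\theta$ on $\Lambda$, away from the
poles. The preceding observation gives
\begin{equation}\label{means}
\begin{aligned}
\int G_{22}\,d\mu&=\bar G_0\int C_q^2\,d\mu+O(Z+\eta^2),\\
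\int \zeta S_q^2\,d\mu&=\int S_q^2\,d\mu+O(Z+\eta^2).
\end{aligned}
\end{equation}

To estimate the cross term we use $\bar\omega\ne0$. Let
$\bar H(\tilde\theta)$ be the mean of $H(\tau,\tilde\theta,0)$ over $\tau$.
Its mean over $\tilde\theta$ vanishes, so we can solve
$\bar\omega\,\partial_{\tilde\theta}\xi_0=\bar H$ for a function
$\xi_0(\tilde\theta)$. We can then solve
$\partial_\tau\xi_1=H|_\Lambda-\omega\,\partial_{\tilde\theta}\xi_0$ for a
function $\xi_1(\tau,\tilde\theta)$. Let $\xi$ be a smooth function which
equals $\xi_0+z\xi_1$ near $\Lambda$. By \eqref{flow} we have
$G_{12}=\cX\xi+O(z^2)$, and \eqref{cob} yields
\begin{equation}\label{cross}
\int G_{12}\,d\mu=O(Z^2+\eta^2).
\end{equation}
We substitute \eqref{means} and \eqref{cross} into \eqref{total}, and use
$\eta^2Z\le\eta Z^2+\eta^3$. For small $\eta$ the result is
\begin{equation}\label{almost}
\int G\,d\mu\ \ge\ cZ^2+\eta^2\,\bar G_0\int C_q^2\,d\mu-O(\eta^3).
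\end{equation}

It remains to exploit \eqref{force}. By \eqref{flow} we have
$\cX S_q=O(|z|)$, and on the support of $\zeta$ we have
$\dot u^2=1+O(z^2+\eta^2)$. Hence
$$\cX_\eta(zS_q)=\eta^2\,\zeta S_q^2+O\big(z^2+\eta^2|z|+\eta^4\big).$$
The left hand side has integral zero. Together with \eqref{means} this
gives
\begin{equation}\label{drift}
\eta^2\int S_q^2\,d\mu=O(Z^2+\eta^4).
\end{equation}
Finally $C_q^2+S_q^2=1$ near $\Lambda$, so that
$1=\int(C_q^2+S_q^2)\,d\mu+O(Z^2)$. Multiplying by $\eta^2$, and using
\eqref{drift} and \eqref{second}, we find a constant $C_1$, independent of
$\eta$ and $\mu$, with
$$\eta^2\le C_1\Big(cZ^2+\eta^2\,\bar G_0\int C_q^2\,d\mu+\eta^4\Big).$$
Now \eqref{almost} becomes
$$\int G\,d\mu\ \ge\ \frac{\eta^2}{C_1}-O(\eta^3).$$
For small $\eta$ this is positive for all invariant measures $\mu$
simultaneously. The Claim of Section 3 applies, and Theorem A is proved.

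\bigskip

\begin{rem*}
For $\eta=0$ all the data are invariant under the full circle, and
$G=2cz^2$ is non-negative. It vanishes exactly on the meridians, and the
theorem of Hsiang and Kleiner shows that no circle invariant choice can
satisfy the hypothesis of the Claim. The construction above removes this
last obstruction with an arbitrarily high frequency $q$. The parameters
$\eta$, $s$ and $\e$ are chosen after $q$, in this order, and we obtain no
bound on the pinching which is uniform in $q$. We do not know whether an
isometry of large order is compatible with positive curvature and Euler
characteristic greater than $4$.
\end{rem*}

\end{document}
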